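\documentclass[12pt]{amsart}
\usepackage{enumerate,amssymb,geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Uc}{\mathcal{U}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\begin{abstract}
Let $X$ be a regular scheme, flat and projective over $\Zz$. We prove that the integral Chow group of $X$ is generated by push-forwards of regular schemes, and that below the middle dimension it is generated by regular closed subschemes. This is the arithmetic counterpart of a theorem of Koll\'ar and Voisin. The proof assumes neither resolution of singularities nor the $abc$ conjecture.
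\end{abstract}

\title{Smoothing cycles on arithmetic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
The smoothing problem, which goes back to Borel and Haefliger \cite{BH}, asks whether the cycles on a nonsingular variety are equivalent to combinations of nonsingular subvarieties. We consider it for an \emph{arithmetic variety} $X$, that is, a connected regular scheme which is flat and projective over $\Zz$. We prove that $\CH_d(X)$ is generated by the classes of regular closed subschemes as soon as
\[
2d<\dim X.
\]
Dimensions are Krull dimensions, coefficients are integers, and nothing is assumed about the singular fibers of $X$. The subschemes can be chosen transverse to finitely many given regular subschemes. For arbitrary $d$ the same holds with projective morphisms in place of closed embeddings (Theorem~\ref{th:main}).\\

Over a field of characteristic zero, and below the middle dimension, the problem was solved by Hironaka \cite{Hir} for $d\leq 3$, by Kleiman \cite{Kle} up to a factorial, and by Koll\'ar and Voisin \cite[Theorem~1.2]{KV} in general. See \cite{Ben} for a survey, and \cite{Hua} for a version in algebraic cobordism. The proof in \cite{KV} depends on
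\begin{enumerate}[(a)]
\item \label{res} resolution of singularities,
\item \label{ber} Bertini's theorem and generic smoothness.
\end{enumerate}
Over $\Zz$, statement \eqref{res} is known up to dimension three \cite{CP}, and the alterations of \cite{dJ} introduce denominators. Generic smoothness fails in the closed fibers. Poonen's Bertini theorem for regular schemes over $\Zz$ \cite[Theorem~5.1]{Poo} is conditional on the $abc$ conjecture, and Autissier's \cite{Aut} requires an extension of the ground ring. We know of no earlier unconditional smoothing theorem for arithmetic varieties in this range, even with rational coefficients.\\

Our proof has three steps. We first write any cycle in terms of local complete intersection schemes, using expansions in the style of MacLane's key polynomials \cite{Mac} and Tevelev's tropical compactifications \cite{Tev}; the idea of re-embedding in a toric variety by means of such polynomials is Teissier's \cite{Tei}. Following the strategy of \cite{KV}, we then write the cycle as a push-forward of an intersection of divisors. Here the morphism has to be smooth outside a subset of large codimension. We obtain it by iterating generic links, a technique found in \cite{Hir} and \cite{HU}. This puts the cycle in a family parametrized by an affine space over $\Zz$. Finally we restrict the family to the spectrum of a ring of integers of prescribed degree, selected by a sieve which rests on a theorem of Bhargava, Shankar and Wang \cite{BSW}.

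\section{Notations}
\subsection{Schemes}
Unless another base is indicated, schemes are quasi-projective over $\Zz$ and products are taken over $\Zz$. The fibers of a scheme $Y$ over $\Spec\Zz$ are written $Y_\Qq$ and $Y_p$. The empty scheme has dimension $-\infty$, and is also considered to be of pure dimension $d$ for every $d$. The \emph{affine space of rank $b$} is $\Aa^b_\Zz$. The letter $F$ stands for the $p$-th power map on $\Fbar$-points.

We fix an arithmetic variety $X$ of dimension $n+1$, and an integer $q\geq 0$.

\subsection{Complete intersections}
A noetherian scheme or ring is \emph{lci} if its local rings are complete intersections. Such a scheme is Cohen--Macaulay, its effective Cartier divisors are lci, and its closed embeddings into regular schemes are regular embeddings. For schemes of finite type over a field, the property is insensitive to extensions of the field. A flat scheme of finite type over a regular scheme is lci along any lci fiber. See \cite[IV, \S19]{EGA}.

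\subsection{Chow groups}
We use Chapters 1--6 of \cite{Ful}, which apply over $\Zz$ by \cite[\S20.1]{Ful}, and grade Chow groups by Krull dimension or by codimension. Let $M$ be an integral scheme, and $Y\subset M$ a closed subscheme of pure codimension $c\geq1$ which is regularly embedded at its generic points. Let $\pi\colon M'\to M$ be projective and birational, with $M'$ integral and $E=\pi^{-1}Y$ a Cartier divisor. By \cite[\S4.2, \S4.3]{Ful} we have in $\CH(Y)$
\begin{equation}\label{eq:segre}
\pi_*\big(c_1(\Oc(-E))^{c-1}\cap[E]\big)=[Y].
\end{equation}

\subsection{Transversality}
Let $T\subset X$ be a connected regular closed subscheme. A morphism $Y\to X$ is \emph{transverse} to $T$ if $Y\times_XT$ is regular, of pure dimension $\dim T-q$. For $T=X$ this says that $Y$ is regular, of pure dimension $\dim X-q$.

\subsection{Closed embeddings}\label{ss:emb}
Consider a morphism between two schemes which are projective over a base $B$. The points of $B$ where the induced morphism of fibers is a closed embedding form an open subset, above which the morphism is a closed embedding \cite[III, 4.6.7]{EGA}. On a geometric fiber, the condition amounts to injectivity on points and on tangent vectors.

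\subsection{Negligible sets}\label{ss:neg}
A subset of an affine space $B$ is \emph{negligible} if some primitive polynomial with integer coefficients vanishes on it. By Gauss's lemma, a finite union of negligible sets is negligible. A constructible subset which is dense in no fiber of $B\to\Spec\Zz$ is negligible. Indeed each generic point of its closure is a zero of a nonzero polynomial over $\Qq$ or $\Ff_p$, hence of a primitive one.

\subsection{Universal zero schemes}\label{ss:univ}
Let $L_1,\dots,L_c$ be very ample line bundles on a scheme $M$, with $c\geq1$. For each $i$ choose an immersion of $M$ into a projective space, under which $\Oc(1)$ restricts to $L_i$. Let $A$ be the affine space of tuples $(\ell_1,\dots,\ell_c)$ of linear forms on these projective spaces. The \emph{universal zero scheme} $Z\subset M\times A$ is defined by $\ell_1=\dots=\ell_c=0$. It is a vector subbundle of corank $c$, and its class is the pull-back of $c_1(L_1)\cdots c_1(L_c)\cap[M]$. We will use two counts, valid over any algebraically closed field.
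\begin{enumerate}[(A)]
\item \label{two} The tuples vanishing on a given subscheme of length two form a linear subspace of codimension $2c$.
\item \label{jet} Let $V$ be a $\rho$-dimensional subspace of the tangent space at a point $x$. The tuples which vanish at $x$, and whose differentials are linearly dependent on $V$, form a subset of codimension at least $\rho+1$.
\end{enumerate}
For \eqref{jet}, note that the differentials on $V$ can be prescribed freely, and that the $c\times\rho$ matrices of rank $<c$ have codimension $\max(\rho-c+1,0)$.

\section{Complete intersection models}
Write $K_j=\Qq(x_1,\dots,x_j)$. A \emph{monomial} in elements $Q_1,\dots,Q_r$ is a product $aQ_1^{k_1}\cdots Q_r^{k_r}$ with $a\in\Qq^\times$ and $k_i\in\Zz$.

\begin{definition}
A sequence $Q_1,\dots,Q_r$ in $K_N^\times$ is \emph{complete} if it is the concatenation of $N$ blocks with the following properties.
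\begin{enumerate}[(i)]
\item The $j$-th block starts with $x_j$ and is contained in $K_{j-1}[x_j]$.
\item If the indices $l<i$ are in the same block, then $Q_i$ is a polynomial in $Q_l$ whose nonzero coefficients are monomials in $Q_1,\dots,Q_{l-1}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lemm:complete}
Given finitely many elements of $K_N^\times$, there is a complete sequence in which they are all monomials.
\end{lemma}
\begin{proof}
We use induction on $N$, the case $N=0$ being clear. Write the elements as quotients of polynomials in $K_{N-1}[x_N]$. Denote by $P^*$ the quotient of a nonzero polynomial $P$ by its leading coefficient. Let $\mathcal Q$ be the smallest set of nonconstant monic polynomials such that:
\begin{itemize}
\item $\mathcal Q$ contains $x_N$, and $P^*$ for each nonconstant numerator or denominator $P$;
\item if $P,Q\in\mathcal Q$ satisfy $\deg Q\leq\deg P$, and $P=\sum a_kQ^k$ with $\deg a_k<\deg Q$, then $\mathcal Q$ contains $a_k^*$ for each nonconstant $a_k$.
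\end{itemize}
The second rule produces polynomials of smaller degree than both $P$ and $Q$. By descending induction on the degree, $\mathcal Q$ is finite. We take it as the last block, ordered by nondecreasing degree and starting with $x_N$. Each $a_k^*$ then equals $1$ or precedes $Q$. The other blocks are obtained by applying the induction hypothesis to the leading coefficients of the numerators, of the denominators, and of all the nonzero $a_k$.
\end{proof}

\begin{lemma}\label{lemm:initial}
Let $Q_1,\dots,Q_r$ be a complete sequence. Let $O$ be a discrete valuation ring with uniformizer $\varpi$, whose fraction field $L$ has characteristic zero. Let $t_1,\dots,t_r\in L^\times$, and put
\[
y_i=Q_i/t_i,\qquad R_i=O[y_1^{\pm1},\dots,y_i^{\pm1}]\subset L(x_1,\dots,x_N).
\]
Then the ring $R_r/\varpi$ is lci (possibly zero).
\end{lemma}
\begin{proof}
We construct, by induction on $i\geq1$, an index $l\leq i$ in the block of $i$, an lci algebra $C$ over $O/\varpi$, and a localization homomorphism $C[y]\to R_i/\varpi$ which sends $y$ to $y_l$, and such that $y_1,\dots,y_{l-1}$ are images of units of $C$. This implies that $R_i/\varpi$ is lci.

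If $i$ starts a block, then $y_i$ is transcendental over $R_{i-1}$, where $R_0=O$. We take $l=i$ and $C=R_{i-1}/\varpi$.

Otherwise, let $l$ and $C$ be the data for $i-1$. By completeness,
\[
y_i=\sum_{k\in J}\varpi^{m_k}u_ky_l^k,
\]
where $J$ is a nonempty finite set of nonnegative integers, $m_k\in\Zz$, and $u_k$ lies in the group generated by $O^\times$ and $y_1,\dots,y_{l-1}$. Put $m=\min m_k$ and $g=\varpi^{-m}y_i\in R_{i-1}$. Modulo $\varpi$, the element $g$ is the image of a polynomial of $C[y]$ whose leading coefficient is a unit. Hence it is a nonzerodivisor in $R_{i-1}/\varpi$.

If $m\geq0$, then $R_i$ is a localization of $R_{i-1}$, and we keep $l$ and $C$. If $m<0$, consider the surjection
\[
R_{i-1}[y]/(\varpi^{-m}y-g)\to R_{i-1}[y_i].
\]
It is bijective after inverting $\varpi$. Its source has no $\varpi$-torsion, because $\varpi^{-m}y-g$ is a nonzerodivisor modulo $\varpi$. So it is bijective, and $R_i/\varpi=(R_{i-1}/(\varpi,g))[y^{\pm1}]$. We replace $l$ with $i$, and $C$ with the lci ring $R_{i-1}/(\varpi,g)$.
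\end{proof}

Let $G$ be the split torus of rank $r$ over $\Zz$. The next lemma is a form of the principalization of monomial ideals, compare \cite{Gow}.

\begin{lemma}\label{lemm:toric}
Consider finitely many morphisms from $G_\Qq$ to projective spaces, whose nonzero components are monomials in the coordinates of $G$. They all extend to some arithmetic variety $V$ with an action of $G$, such that $V_\Qq$ contains $G_\Qq$ equivariantly as an open subscheme.
\end{lemma}
\begin{proof}
It suffices to arrange that, at each point of $V$, any quotient of two nonzero components is regular or has a regular inverse. Start with $\Pp^r_\Zz$. The divisors of these quotients are supported on the coordinate hyperplanes and finitely many closed fibers. These are regular $G$-stable divisors $D_i$ with normal crossings. This situation persists when we blow up an intersection $D_i\cap D_j$, take strict transforms, and add the exceptional divisor.

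We treat the quotients one at a time. Let $\sum a_iD_i$ be the divisor of one of them. Call $(i,j)$ a bad pair, of weight $a_i-a_j$, if $a_i>0>a_j$ and $D_i$ meets $D_j$. Blowing up $D_i\cap D_j$ for a bad pair of maximal weight removes that pair. A new bad pair consists of the exceptional divisor and the transform of some $D_k$ meeting both $D_i$ and $D_j$. Since $a_j<a_i+a_j<a_i$, its weight is less than that of the bad pair $(i,k)$ or $(k,j)$. So no bad pair remains after finitely many steps.
\end{proof}

\begin{proposition}\label{prop:lci}
For every nonzero ideal sheaf $I$ on $\Pp^N_\Zz$, with $N\geq1$, there is a projective birational morphism $M\to\Pp^N_\Zz$ such that $M$ is integral and lci, and $I\Oc_M$ is invertible.
\end{proposition}
\begin{proof}
Choose nonzero forms of the same degree which generate $I$, and let $g_0,\dots,g_k\in K_N^\times$ be their dehomogenizations. By Lemma~\ref{lemm:complete}, these are monomials in a complete sequence $Q_1,\dots,Q_r$. Let
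\[
U=\Spec\Qq[Q_1^{\pm1},\dots,Q_r^{\pm1}]\subset G_\Qq.
\]
Its function field is $K_N$. The morphisms $(1:x_1:\dots:x_N)$ and $(g_0:\dots:g_k)$ on $U$ are restrictions of monomial morphisms on $G_\Qq$. Let $U'$ be the closure of $U$ in $\Pp^r_\Qq$. The rule $t\mapsto t^{-1}U'$ defines a third morphism, from $G_\Qq$ to a Hilbert scheme of $\Pp^r_\Zz$. It is monomial as well, because $G$ acts diagonally on the Pl\"ucker coordinates of the Hilbert scheme.

Extend these three morphisms to $V$ by Lemma~\ref{lemm:toric}, and let $M$ be the closure of $U$ in $V$. The first two map $M$ birationally to the closure of the graph of $(g_0:\dots:g_k)$, which is the blow-up of $I$. It remains to see that $M$ is lci.

The third morphism gives a flat family in $V\times\Pp^r$. Let $\Uc$ be its intersection with $V\times G$. By flatness, $\Uc$ is the schematic closure of its part above $G_\Qq$, namely $\{(t,s):ts\in U\}$. Therefore, as in \cite{Tev}, the automorphism $(v,s)\mapsto(sv,s)$ of $V\times G$ identifies $\Uc$ with $M\times G$.

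Let $v$ be a closed point of $M$. Choose a discrete valuation ring $O$ which dominates $\Oc_{V,v}$ and has the same fraction field $L$. The generic point of $V$ is a point $t\in G(L)$. The closed subscheme $\Uc\times_V\Spec O$ of $G_O$ is flat over $O$, with generic fiber $t^{-1}U_L$. It is thus the spectrum of the ring $R_r$ of Lemma~\ref{lemm:initial}. By that lemma the fiber $\Uc_v$ is lci, so that $\Uc$ is lci at $(v,1)$. Hence $M\times G$ is lci at $(v,1)$. Cutting by the equations of $1\in G$, we find that $M$ is lci at $v$.
\end{proof}

\begin{corollary}\label{cor:lci}
For any projective scheme $P$, the group $\CH_d(P)$ is generated by the push-forwards of the classes $[Y]$, where $Y$ is lci, of pure dimension $d$, and projective over $P$.
\end{corollary}
\begin{proof}
Let $Z\subset P$ be integral and closed. Embed $Z$ in some $\Pp^N_\Zz$ with $N\geq1$, in positive codimension, and apply Proposition~\ref{prop:lci} to its ideal. The inverse image $E$ of $Z$ is lci and equidimensional. By \eqref{eq:segre}, the class $[Z]$ is the push-forward of a product of first Chern classes on $E$. On a projective scheme, every line bundle is the difference of two effective Cartier divisors, since a sufficiently ample bundle has a section vanishing at no associated point. We conclude by using this repeatedly.
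\end{proof}

\section{Generic links}
Put $m=n+q+2$ and $P=X\times\Pp^m$.

\begin{definition}
A \emph{family} over an affine space $B$ is a projective morphism $Y\to P\times B$, where $Y$ is lci and of pure dimension $\dim(P\times B)-q$. Its \emph{class} $\langle Y\rangle$ is the image of $[Y]$ in $\CH^q(P\times B)=\CH^q(P)$. Its \emph{excess} is
\[
\epsilon(Y)=\dim\Sigma-\dim(X\times B),
\]
where $\Sigma\subset Y$ is the locus where $Y\to X\times B$ is not smooth.
\end{definition}

The class and the excess do not change when we multiply $Y$ and $B$ by an affine space.

\begin{lemma}\label{lemm:link}
The group $\CH^q(P)$ is generated by the classes of families of negative excess.
\end{lemma}
\begin{proof}
By Corollary~\ref{cor:lci}, it is generated by classes of families. Let $Y$ be a family over $B$ with $\epsilon(Y)\geq0$. We will write its class as a difference of classes of two families of smaller excess.

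Embed $Y$ in $M=P\times B\times\Pp^N$, over $P\times B$, with $N\geq1$. This is a regular embedding of codimension $c=q+N$. Let $\pi\colon M'\to M$ be its blow-up. The scheme $M'$ is lci, being locally defined by $c-1$ equations in $M\times\Aa^{c-1}$, and the exceptional divisor $E$ is a $\Pp^{c-1}$-bundle over $Y$. Choose a very ample bundle $L$ on $M$ such that $L'=\pi^*L\otimes\Oc(-E)$ is very ample. For $0<j<c$, the class $\pi_*(c_1(\Oc(-E))^j\cap[M'])$ vanishes, since it is supported on $Y$ and has dimension $>\dim Y$. Thus \eqref{eq:segre} gives
\[
\pi_*\big(c_1(L')^c\cap[M']\big)=c_1(L)^c\cap[M]-[Y].
\]
Let $Y_1\subset M\times A_1$ and $Y_2\subset M'\times A_2$ be the universal zero schemes for $c$ copies of $L$ and of $L'$. Then $Y_i$ is a family over $B\times A_i$, and $\langle Y\rangle=\langle Y_1\rangle-\langle Y_2\rangle$.

Let $a$ be the rank of $A_2$. The part of $Y_2$ above $\pi^{-1}\Sigma$ has dimension
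\[
(\dim\Sigma+c-1)+(a-c)=\dim(X\times B\times A_2)+\epsilon(Y)-1.
\]
Outside $\pi^{-1}\Sigma$, the morphism $M'\to X\times B$ is smooth, of relative dimension $\rho=m+N$. There $Y_2\to X\times B\times A_2$ is smooth wherever the differentials of the $c$ equations are independent on the relative tangent space. By \ref{ss:univ}\,\eqref{jet}, the remaining points form a set of dimension at most
\[
\dim M'+a-\rho-1=\dim(X\times B\times A_2)-1.
\]
Hence $\epsilon(Y_2)\leq\epsilon(Y)-1$. The last count, applied to $M$, gives $\epsilon(Y_1)\leq-1$.
\end{proof}

\begin{proposition}\label{prop:family}
Let $z\in\CH^q(X)$. There are an affine space $B$, an lci scheme $Z=Z^+\sqcup Z^-$ of pure dimension $\dim(X\times B)-q$, and a projective morphism $Z\to X\times B$ sending $[Z^+]-[Z^-]$ to the pull-back of $z$, with the following properties.
\begin{enumerate}[(i)]
\item \label{f:smooth} There is a closed subset $S\subset B$, of codimension at least two in each fiber over $\Spec\Zz$, such that the part $Z^\circ$ of $Z$ above $B-S$ is smooth over $X$.
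\item \label{f:trans} For each connected regular closed subscheme $T\subset X$, there is a negligible closed subset $S_T\supset S$ such that $Z\times_BC\to X$ is transverse to $T$ for every morphism $C\to B-S_T$ with $C$ \'etale over $\Zz$.
\item \label{f:emb} If $2q\geq n+2$, there is a closed subset $S'\supset S$, of codimension at least two in each fiber over $\Spec\Zz$, such that $Z\to X\times B$ is a closed embedding above $B-S'$.
\item \label{f:frob} If $2q\geq n+2$, then for each prime $p$ and each $j\geq1$ there is a negligible set $S_{p,j}$ such that the fibers $Z_a$ and $Z_{F^ja}$ have disjoint images in $X(\Fbar)$, for all $a\in B(\Fbar)$ outside $S_{p,j}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lemm:link} to the pull-back $z_P$ of $z$ to $P$. We may assume that all the families which occur are over the same affine space $B_0$. The class $z$ is the push-forward of $c_1(\Oc(1))^m\cap z_P$. On each family, write $\Oc(1)$ as a difference of very ample bundles, and expand the product. Taking disjoint unions, we obtain a family $W=W^+\sqcup W^-$ over $B_0$ of negative excess, and very ample bundles $L_1,\dots,L_m$ on $W$, such that
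\[
c_1(L_1)\cdots c_1(L_m)\cap\big([W^+]-[W^-]\big)
\]
pushes forward to the pull-back of $z$ to $X\times B_0$. Let $Z\subset W\times A$ be the universal zero scheme, and $B=B_0\times A$, of rank $b$. Denote by $W^\circ=W-\Sigma$ the smooth locus of $W\to X\times B_0$. Its relative dimension is $r=m-q$.

\eqref{f:smooth} Let $S$ be the image of $Z\cap(\Sigma\times A)$ in $B$. It is closed, and since $\epsilon(W)<0$ its dimension is at most $n+b-m\leq b-2$. The scheme $Z^\circ$ is open in a vector bundle over $W^\circ$, hence smooth over $X$.

\eqref{f:trans} The geometric fibers of $T\to\Spec\Zz$ are equidimensional, hence so are those of $W^\circ\times_XT\to B_0$. Let $\Theta\subset Z^\circ\times_XT$ be the constructible set where the differentials of $\ell_1,\dots,\ell_m$ are dependent on the tangent space to such a fiber. The dimension of this tangent space is at least that of the fiber. So by \ref{ss:univ}\,\eqref{jet} the image of $\Theta$ is dense in no fiber of $B\to B_0$, and is therefore negligible. Let $S_T$ be the union of its closure and of $S$.

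Let $C\to B-S_T$ be as in the statement. The scheme $(W^\circ\times_XT)\times_{B_0}C$ is smooth over $T$, hence regular, of pure dimension $\dim T+r$. It contains $(Z\times_BC)\times_XT$ as the zero scheme of $\ell_1,\dots,\ell_m$. At each closed point of this zero scheme the $\ell_i$ have independent differentials, so they are part of a regular system of parameters.

\eqref{f:emb} Fix a geometric point $a_0$ of $B_0$, and let $f$ be the smooth morphism from $W^\circ_{a_0}$ to the corresponding geometric fiber of $X$. The pairs of distinct points with the same image under $f$, and the tangent directions killed by $df$, depend on at most $n+2r$ parameters. By \ref{ss:univ}\,\eqref{two}, the tuples $(\ell_i)$ vanishing on one of them have codimension at least
\[
2m-(n+2r)=2q-n\geq2.
\]
The statement follows, in view of \ref{ss:emb}.

\eqref{f:frob} Let $a_0\in B_0(\Fbar)$, keep the notation $f$, and let $a=(a_0,(\ell_i))$ be outside $S$. The images of $Z_a$ and $Z_{F^ja}$ meet exactly when there are $w,w'\in Z_a$ with $f(w)=F^jf(w')$. This is a constructible condition on $a$. The pairs of points of $W^\circ_{a_0}$ satisfying this equation depend on at most $n+2r<2m$ parameters, and those with $w\neq w'$ impose $2m$ conditions on $(\ell_i)$. Those with $w=w'$ impose $m$ conditions; they lie above the finite set $X(\Ff_{p^j})$, so depend on at most $r<m$ parameters. Hence the points $a$ to be excluded are not dense in $B_p$.
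\end{proof}

\section{A sieve}
Fix $e\geq2$. The \emph{density} of a set of polynomials $h=s^e+c_1s^{e-1}+\dots+c_e\in\Zz[s]$ is the limit, as $H\to\infty$, of its proportion in the box $|c_i|<H^i$. We need two known results.
\begin{itemize}
\item Regularity of $\Zz[s]/(h)$ above a prime $p$ is a condition on $h$ modulo $p^2$, of density $1-p^{-2}$ (Lenstra, see \cite[Proposition~3.5]{ABZ}).
\item The irreducible $h$ such that $\Zz[s]/(h)$ is the ring of integers of its fraction field have density $\prod_p(1-p^{-2})$ \cite[Theorem~1.2]{BSW}.
\end{itemize}

\begin{proposition}\label{prop:sieve}
Let $\nu\geq1$ be an integer, and $D\subset\Aa^1_{\Zz[1/\nu]}$ the zero scheme of a monic polynomial $g$ of degree $k\geq1$ with invertible discriminant. Assume that $e\geq2k$. For each prime $p\mid\nu$, let $h_p\in\Ff_p[s]$ be monic and irreducible of degree $e$. Then there is a monic $h\in\Zz[s]$ of degree $e$, with zero scheme $C\subset\Aa^1_\Zz$, such that:
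\begin{enumerate}[(i)]
\item \label{s:cong} $h\equiv h_p$ modulo $p$, for each $p\mid\nu$;
\item \label{s:reg} $C$ is regular;
\item \label{s:pair} $C\cap D$ has at most one $\Fbar$-point, for each $p\nmid\nu$;
\item \label{s:red} $h$ restricts to a uniformizer of $D$ at each closed point of $C\cap D$.
\end{enumerate}
\end{proposition}
\begin{proof}
Implied constants depend only on $g$, $\nu$ and $e$. Let $K$ be the splitting field of $g$, and $p\nmid\nu$. Condition \eqref{s:pair} fails at $p$ exactly when a prime of $K$ above $p$ divides $h(\alpha)$ and $h(\alpha')$, for two distinct roots $\alpha,\alpha'$ of $g$. Given the other coefficients, this leaves $O(1)$ values for $(c_{e-1},c_e)$ modulo $p$. Condition \eqref{s:red} fails at $p$ exactly when $\mathfrak p^2$ divides $h(\alpha)$, for a root $\alpha$ and a prime $\mathfrak p$ of $\Qq(\alpha)$ above $p$. As $\mathfrak p$ is unramified, this leaves $O(1)$ values for $c_e$ modulo $p^2$.

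Thus the requirements at a prime $p$ are congruence conditions modulo $p^2$, of density $1-O(p^{-2})$. This density is never zero: take $h\equiv h_p$ if $p\mid\nu$, and any $h$ irreducible modulo $p$ otherwise. So the polynomials meeting the requirements at all $p\leq w$ have a density which is bounded below by a positive constant independent of $w$. It suffices to show that those among them which fail at some $p>w$ have an upper density tending to $0$ as $w\to\infty$.

For \eqref{s:reg}, the two results above bound this upper density by
\[
\prod_{p\leq w}(1-p^{-2})-\prod_p(1-p^{-2}).
\]

For \eqref{s:pair} we use Ekedahl's method \cite{Eke}. A prime $w<p\leq H$ excludes a proportion $O(p^{-2})$ of the box, for a total of $O(1/w)$. To handle $p>H$, observe that $h(\alpha)-h(\alpha')$ does not involve $c_e$, and vanishes on a proportion $O(1/H)$ of the box. When it is nonzero, it has bounded denominator and norm $O(H^{e[K:\Qq]})$, hence $O(1)$ prime divisors of residue characteristic $p>H$. Each of them excludes at most one value of $c_e$ modulo $p$. These primes together exclude a proportion $O(1/H)$.

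For \eqref{s:red}, fix a root $\alpha$, of degree $\kappa\leq k$. We may discard the $h$ with $h(\alpha)=0$, which have density zero. The norm of $h(\alpha)$ is $O(H^{e\kappa})$, so only primes $p=O(H^{e\kappa/2})$ occur. Fix $\mathfrak p$, and all the coefficients but the last $\kappa$. These range over a box with sides at least $H^{e-\kappa+1}$. Two distinct polynomials with $\mathfrak p^2\mid h(\alpha)$ differ by a polynomial of degree $<\kappa$, whose value at $\alpha$ is nonzero and divisible by $\mathfrak p^2$. Taking norms, we see that their distance is at least a constant times $p^{2/\kappa}$. Hence $\mathfrak p$ excludes a proportion $O(p^{-2}+H^{-\kappa(e-\kappa+1)})$. The sum over all $\mathfrak p$ with $p>w$ is
\[
O\big(1/w+H^{\kappa(\kappa-1-e/2)}\big),
\]
and the exponent of $H$ is negative since $e\geq2\kappa$.
\end{proof}

\section{Smoothing}
\begin{theorem}\label{th:main}
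Let $X$ be an arithmetic variety, $q\geq0$, and $T_1,\dots,T_l$ connected regular closed subschemes of $X$. The group $\CH^q(X)$ is generated by the classes $f_*[Y]$, where $Y$ is connected and regular, of dimension $\dim X-q$, and $f\colon Y\to X$ is a projective morphism transverse to each $T_i$.

If $2q>\dim X$, it is generated by those classes for which $f$ is moreover a closed embedding.
\end{theorem}
\begin{proof}
We may assume that $T_1=X$. Let $z\in\CH^q(X)$, and take $Z\to X\times B$ as in Proposition~\ref{prop:family}, with $B$ of rank $b$. We will show that $ez$ is a combination of classes of the required kind for every large integer $e$. The theorem follows, since $z=(e+1)z-ez$. We refer to the case $2q\geq n+2$ as the \emph{embedded case}.

\emph{Step 1: the sets to avoid.} In the embedded case, let $\Delta\subset B\times B$ be the image of $Z^\circ\times_XZ^\circ$. Let $\Delta'$ be the image of the relative tangent bundle of $Z^\circ\to X$ in the tangent bundle $B\times B$ of $B$. As $Z^\circ\to X$ is smooth of relative dimension $b-q$, the fibers of these two constructible sets over $\Spec\Zz$ have dimension at most
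\begin{equation}\label{eq:codim}
n+2(b-q)\leq2b-2.
\end{equation}
By \ref{ss:neg}, some primitive polynomial $\Psi$ vanishes on $\Delta$. Let $\delta$ be its degree. Outside the embedded case we put $\Psi=1$ and $\delta=0$.

Choose a primitive polynomial $\Phi$ on $B$ which vanishes on each $S_{T_i}$. In the embedded case we also require it to vanish on $S'$, and on the finitely many $S_{p,j}$ with $p^j\leq\delta$.

\emph{Step 2: a rational curve in $B$.} There is a vector $N=(N_1,\dots,N_b)$ of integers $\geq2$ such that, for vectors $\lambda,\mu\in\Zz^b$:
\begin{itemize}
\item $N\cdot\lambda\neq0$ when $0<\|\lambda\|_\infty\leq\max(\delta,\deg\Phi)$;
\item $(N\cdot\lambda)/(N\cdot\mu)$ is not an integer $>\delta$ when $\|\lambda\|_\infty\leq\delta$ and $0<\|\mu\|_\infty\leq\delta$.
\end{itemize}
Indeed these are finitely many conditions on $N\in\mathbb R^b_{>0}$, open and invariant under scaling, and they hold when the $N_i$ are linearly independent over $\Qq$. For $u,v\in\Zz^b$, define
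\[
\phi\colon\Aa^1_\Zz\to B,\qquad\phi_i(s)=s^{N_i}+u_is+v_i.
\]
Write $\phi^Q=(\phi_1^Q,\dots,\phi_b^Q)$. By the choice of $N$, substituting $\phi$ turns the monomials of $\Phi$ into monic polynomials of distinct degrees. The same holds for $\Psi$ and $(\phi,\phi^Q)$, for any integer $Q>\delta$. Consequently,
\begin{equation}\label{eq:nonzero}
\Phi(\phi)\text{ and }\Psi(\phi,\phi^Q)\text{ are nonzero modulo every prime, for all }Q>\delta.
\end{equation}

Put $\mathcal Y=Z\times_B\Aa^1$ and $\mathcal Y_i=\mathcal Y\times_XT_i$. Let $(u,v)$ vary in $\Aa^{2b}_\Qq$. As functions of $(s,u,v)$, both $\phi(s)$ and $(\phi(s),\phi'(s))$ define smooth morphisms. So does $(\phi(s),\phi(s'))$, as a function of $(s,s',u,v)$ with $s\neq s'$. By counting dimensions, with \eqref{eq:codim}, and by generic smoothness in characteristic zero, we can therefore choose $u,v\in\Zz^b$ so that the following holds over $\Qq$.
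\begin{itemize}
\item The curve $\phi$ avoids $S$, and $(\mathcal Y_i)_\Qq$ is smooth, of pure dimension $\dim T_i-q$.
\item In the embedded case, $\phi$ avoids $S'$ and $(\phi,\phi')$ avoids $\Delta'$. Moreover only finitely many pairs of distinct algebraic numbers $s,s'$ satisfy $(\phi(s),\phi(s'))\in\Delta$.
\end{itemize}
In the embedded case, $\mathcal Y_\Qq\to X_\Qq$ is then unramified. Indeed, a tangent vector killed by this morphism has zero image in $\Aa^1$, as $(\phi,\phi')$ avoids $\Delta'$. It is thus tangent to a fiber of $Z\to B$, and it vanishes since $\phi$ avoids $S'$.

\emph{Step 3: the good primes.} Each morphism $(\mathcal Y_i)_\Qq\to\Aa^1_\Qq$ has finitely many critical values. Let $g\in\Qq[s]$ be a nonconstant monic separable polynomial vanishing at all of them, and in the embedded case at both members of each of the pairs just found. Stratify the critical loci by smooth subvarieties; the function $g$ vanishes on these. Spreading out, we find an integer $\nu\geq1$ such that over $\Zz[1/\nu]$:
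\begin{enumerate}[(1)]
\item the polynomial $g$ is defined, and its zero scheme $D$ is finite \'etale;
\item \label{g:crit} each $\mathcal Y_i$ is smooth, of pure dimension $\dim T_i-q+1$, and the locus where $\mathcal Y_i\to\Aa^1$ is not smooth is a union of locally closed subschemes which map smoothly to $D$;
\item \label{g:emb} in the embedded case, $\mathcal Y\to X$ is unramified, $\phi$ avoids $S'$, and any two distinct geometric points $s,s'$ with $(\phi(s),\phi(s'))\in\Delta$ lie on $D$.
\end{enumerate}

\emph{Step 4: the other primes.} Let $p\mid\nu$. Consider the elements of $\Ff_{p^e}$ which lie in a proper subfield, or are roots of $\Phi(\phi)$, or are roots of $\Psi(\phi,\phi^{p^j})$ for some $1\leq j\leq e/2$ with $p^j>\delta$. By \eqref{eq:nonzero} their number is $O(p^{e/2})$, with a constant independent of $e$. So for large $e$ we can choose, for each $p\mid\nu$, an element $\xi_p\in\Ff_{p^e}$ which is not among them. Let $h_p$ be its minimal polynomial. Assuming $e\geq2\deg g$, we take $h$ and $C$ as in Proposition~\ref{prop:sieve}, and put
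\[
Y=\mathcal Y\times_{\Aa^1}C=Z\times_BC=Y^+\sqcup Y^-.
\]
As $C$ is finite over $\Zz$, the morphism $f\colon Y\to X$ is projective.

\emph{Step 5: transversality.} Let $y$ be a closed point of $Y\times_XT_i$, of residue characteristic $p$. We show that the local ring at $y$ is regular, of dimension $\dim T_i-q$. If $p\mid\nu$, a neighborhood of $C_p$ in $C$ is \'etale over $\Zz$ and is mapped by $\phi$ into $B-S_{T_i}$. Then Proposition~\ref{prop:family}\,\eqref{f:trans} applies.

If $p\nmid\nu$, it suffices by \eqref{g:crit} to show that $h\notin\mathfrak m^2$, where $\mathfrak m$ is the maximal ideal of $\Oc_{\mathcal Y_i,y}$. When $\mathcal Y_i\to\Aa^1$ is smooth at $y$, this follows from the regularity of $C$. Otherwise $y$ lies on a subscheme $\Gamma\subset\mathcal Y_i$ which is smooth over $D$. By Proposition~\ref{prop:sieve}\,\eqref{s:red}, the restriction of $h$ is not in the square of the maximal ideal of $\Oc_{\Gamma,y}$, and a fortiori $h\notin\mathfrak m^2$.

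So $f$ is transverse to each $T_i$. In particular $Y$ is regular, of pure dimension $\dim X-q$.

\emph{Step 6: the embedded case.} By \ref{ss:emb}, it suffices to prove that $f$ is a closed embedding over each $\Fbar$. If $p\nmid\nu$, it is unramified by \eqref{g:emb}. Again by \eqref{g:emb}, two distinct points with the same image would lie above two distinct $\Fbar$-points of $C\cap D$. This is ruled out by Proposition~\ref{prop:sieve}\,\eqref{s:pair}.

If $p\mid\nu$, put $a=\phi(\xi_p)$. The geometric fiber of $Y$ is the disjoint union of the $Z_{F^ja}$, for $j\in\Zz/e$. Each of them embeds, because $\Phi(a)\neq0$. To see that their images are pairwise disjoint, it suffices, after applying a power of $F$, to consider $Z_a$ and $Z_{F^ja}$ with $1\leq j\leq e/2$. If $p^j\leq\delta$, their images are disjoint because $a\notin S_{p,j}$. If $p^j>\delta$, they are disjoint because $\Psi(a,F^ja)\neq0$.

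\emph{Step 7: the class.} The graph of $\phi$ gives a regular embedding $\iota\colon C\to B\times\Aa^1$ of codimension $b+1$. Its inverse image in the Cohen--Macaulay scheme $Z\times\Aa^1$ is $Y$, which has codimension $b+1$ by Step~5. Hence $Y$ is regularly embedded there, and $\iota^![Z^\pm\times\Aa^1]=[Y^\pm]$. The Gysin homomorphism $\iota^!$ commutes with projective push-forwards, and sends the flat pull-back of $z$ to $X\times B\times\Aa^1$ to its flat pull-back to $X\times C$ \cite[Theorem~6.2, Proposition~6.5]{Ful}. Since $X\times C\to X$ is finite and flat of degree $e$, we obtain
\[
f_*[Y^+]-f_*[Y^-]=ez.
\]
It remains to decompose $Y$ into connected components.
\end{proof}

\section{Remarks and consequences}
\subsection{Existence of regular subschemes}
Let $d\geq1$ be such that $2d<\dim X$. Then $X$ contains a connected regular closed subscheme of dimension $d$ which is flat over $\Zz$, and transverse to finitely many given regular subschemes. Indeed $\CH_d(X)$ surjects onto the nonzero group $\CH_{d-1}(X_\Qq)$, so one of the generators of Theorem~\ref{th:main} meets the generic fiber.

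\subsection{Good reduction}
Suppose that $X$ is smooth at the primes $p_1,\dots,p_l$. Taking the components of the fibers $X_{p_i}$ as the given subschemes, we obtain generators which are smooth at these primes. Thus for $2q>\dim X$, the group $\CH^q(X_\Qq)$ is generated by smooth subvarieties whose closure in $X$ is regular, and smooth at $p_1,\dots,p_l$. In the same way, the first part of the theorem shows that $\CH_0(X_\Qq)$ is generated by closed points whose residue field is unramified at $p_1,\dots,p_l$.

\subsection{The bound on the dimension}
The second part of Theorem~\ref{th:main} needs some restriction on $q$. A regular subscheme has a smooth generic fiber, and the second Chern class of the tautological bundle on the complex Grassmannian $G(3,6)$ is not a combination of smooth subvarieties \cite{HRT}. So the statement fails for this Grassmannian over $\Zz$, with $q=2$. We do not know whether the inequality $2q>\dim X$ can be relaxed to $2q\geq\dim X$. The argument does not produce regular hypersurfaces, so it does not remove the hypotheses from Poonen's theorem.

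\end{document}
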